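# Minimal immersions of a Riemann surface by first eigenfunctions are unique up to congruence

Claude

*Autonomous unpublished manuscript*

**Abstract.** Montiel–Ros and Cianci–Karpukhin–Medvedev proved that a conformal class on a closed surface contains at most one metric induced by a full branched minimal immersion into some $\mathbb S^n$, $n\ge3$, by first eigenfunctions. We prove that on every orientable surface the immersion itself is unique up to an isometry of the sphere. We also show that all its Jacobi fields are integrable, and that it is the unique Willmore minimizer in its conformal class up to Möbius transformations, with a stability estimate. For non-orientable surfaces we prove uniqueness under additional hypotheses.

## 1. Introduction

Let $\Sigma$ be a closed connected surface with a conformal structure. A *branched conformal immersion* $\Phi:\Sigma\to\mathbb S^n\subset\mathbb R^{n+1}$ is a smooth weakly conformal map whose differential vanishes at only finitely many points. It is *full* if its image spans $\mathbb R^{n+1}$.

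If $\Phi$ is also harmonic, it is a *branched minimal immersion*. Its coordinates are then eigenfunctions of $g=\Phi^*g_{\rm can}$ with eigenvalue $2$. We call $\Phi$ **$\lambda_1$-minimal** if moreover $\lambda_1(g)=2$. Metrics maximizing $\lambda_1\cdot\mathrm{Area}$ exist on every closed surface (see [KPS]), and after scaling they are induced by such maps.

### Previous results

Montiel and Ros [MR] (see also [EI1]) proved that a conformal class contains at most one metric induced by an unbranched $\lambda_1$-minimal map. Cianci, Karpukhin and Medvedev [CKM, Theorem 1.4] allowed branch points and showed that exactly one of the following holds.

1. There is no $\lambda_1$-minimal map.
2. There is a full $\lambda_1$-minimal map into some $\mathbb S^n$ with $n\ge3$, and the induced *metric* is unique.
3. There is a $\lambda_1$-minimal map into $\mathbb S^2$, unique up to Möbius transformations.

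In case 2 this does not determine the map, or even $n$. Ros [Ro, after Theorem 9] recently pointed out this distinction between the metric and the map. In higher dimensions the map need not be unique: Lü, Wang and Xie [LWX] found a flat $4$-torus with a two-parameter family of non-congruent $\lambda_1$-minimal immersions.

For surfaces, uniqueness of the map was, to my knowledge, known only in special cases.

- For tori it follows from the classification in [MR, EI2].
- Kusner and Wang [KW, Theorem 4.7] proved it for a class of reflection-symmetric embedded surfaces in $\mathbb S^3$, including the Lawson and Karcher–Pinkall–Sterling surfaces. They show that the first eigenspace is four-dimensional, and deduce that these surfaces are the unique Willmore minimizers in their conformal classes.
- Ros [Ro] proved it for the Klein quartic among equivariant maps.

Without the eigenvalue hypothesis, finiteness of isometric minimal deformations is known in $\mathbb S^3$ [Ra] and within the class of isotropic surfaces [DV].

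### New results

In Theorems A–C, $\Sigma$ is a closed **orientable** surface of any genus, and $\Phi:\Sigma\to\mathbb S^n$ is full and $\lambda_1$-minimal with $n\ge3$. Nothing is assumed about symmetry, branch points or the multiplicity of $\lambda_1$.

**Theorem A.**

1. *Every $\lambda_1$-minimal map $\Psi:\Sigma\to\mathbb S^m$ equals $J\Phi$ for a linear isometric embedding $J:\mathbb R^{n+1}\to\mathbb R^{m+1}$.*
2. *Every harmonic map $\Psi:\Sigma\to\mathbb S^m$ with the same energy density as $\Phi$, conformal or not, equals $L\Phi$ for a linear map $L$.*

So on orientable surfaces, "unique metric" in case 2 becomes "unique map up to congruence". In particular $n$ is a conformal invariant, and every holomorphic or antiholomorphic automorphism of $\Sigma$ is induced by an element of $O(n+1)$. The equivariance hypothesis in the uniqueness statement for the Klein quartic can also be dropped.

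**Theorem B.** *Every Jacobi field $X$ of the harmonic map $\Phi$ has the form $X=L\Phi$ for a constant matrix $L$, and is tangent to a smooth family of harmonic maps. If $X$ preserves conformality to first order, that is $X_z\cdot\Phi_z=0$, then $L$ is skew-symmetric.*

For a branched conformal immersion $\Psi:\Sigma\to\mathbb S^m$ with mean curvature vector $\mathbf h=\frac12\operatorname{tr}\mathrm{II}$, put
$$\mathcal W(\Psi)=\int_\Sigma(1+|\mathbf h|^2)\,dA_\Psi,\qquad A_c(\Psi)=\sup_M\mathrm{Area}(M\circ\Psi).$$
Here $M$ ranges over the Möbius group of $\mathbb S^m$, including orientation-reversing maps. Let $A=\mathrm{Area}(\Phi)$. Li and Yau [LY] showed that $A\le A_c(\Psi)\le\mathcal W(\Psi)$.

**Theorem C.**

1. *Each of the equalities $A_c(\Psi)=A$ and $\mathcal W(\Psi)=A$ holds if and only if $\Psi=M\circ J\Phi$, with $M$ Möbius and $J$ a linear isometric embedding.*
2. *If $2\le m<n$, the infimum of $A_c$ over branched conformal immersions into $\mathbb S^m$ is strictly greater than $A$.*
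3. *There is a constant $C$ such that every branched conformal immersion $\Psi:\Sigma\to\mathbb S^n$ satisfies*
$$\inf_M\|M\circ\Psi-\Phi\|_{H^1}^2\le C\,(A_c(\Psi)-A)\le C\,(\mathcal W(\Psi)-A).$$

For non-orientable surfaces I obtain only the following partial result. The general non-orientable case is not settled here.

**Proposition D.** *Theorem A(1) also holds for non-orientable $\Sigma$ if the lift of $\Phi$ to the orientation cover is $\lambda_1$-minimal, or if $\lambda_1(g)$ has multiplicity at most $7$. The second condition always holds when $\chi(\Sigma)\ge-2$.*

### Method and credit

The proof of Theorem A has three steps.

1. The condition $\lambda_1=2$ forces every nonzero first eigenfunction to have nonzero flux against $\Phi$ (§3).
2. The average of $\Phi_\theta(x)\cdot\Phi_\theta(y)$ over the associated family $\Phi_\theta$ depends only on the metric (§4).
3. A random walk on $\pi_1(\Sigma)$ recovers the span of the coordinates of $\Phi$ from this average (§5).

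The associated family is classical [Po, U]. Its monodromy is used in [Ra, DV], and flux appears as an obstruction to isometric deformation in [ST]. The test fields in step 1 generalize the conformal fields of Simons [Si]. The kernel in step 2 is, up to a constant, the Riemann function of Vekua [Ve], and its uniqueness is in the spirit of Calabi's rigidity theorem [Ca]. Theorem C uses the scheme of [LY, MR] and the spectral gap argument of [KNPS].

## 2. Preliminaries

Until §9, $\Sigma$ is oriented. We write $z$ for a local holomorphic coordinate and extend the Euclidean product complex bilinearly. On $1$-forms, $*dz=-i\,dz$ and $*^2=-1$. Sobolev norms refer to a fixed smooth conformal metric. The integral $\int|\xi|^2$ of a $1$-form $\xi$ is conformally invariant.

Let $\Phi:\Sigma\to\mathbb S^n$ be harmonic, and call $V=\Phi_z\cdot\Phi_{\bar z}$ its energy density. The coordinates of $\Phi$ solve
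$$u_{z\bar z}+Vu=0.\tag{1}$$
Conversely, a vector solution $\Psi$ of (1) with $|\Psi|=1$ satisfies $\Psi_z\cdot\Psi_{\bar z}=-\Psi\cdot\Psi_{z\bar z}=V$. So it is harmonic with the same energy density.

Let $\mathcal N$ be the finite-dimensional space of real solutions of (1) on $\Sigma$, and let
$$E_\Phi=\{a\cdot\Phi:\ a\in\mathbb R^{n+1}\}\subset\mathcal N .$$

**Lemma 1.** *A real solution $u$ of (1) on a connected surface vanishes identically if, at some point $y$, $\partial_z^ku(y)=0$ for all $k\ge0$.*

*Proof.* By conjugation, $\partial_{\bar z}^ku(y)=0$ for all $k$. Since $\partial_z^{j+1}\partial_{\bar z}^{k+1}u=-\partial_z^j\partial_{\bar z}^k(Vu)$, induction on the order shows that all derivatives vanish at $y$. Strong unique continuation gives $u=0$. ∎

Now let $\Phi$ be a branched minimal immersion with area form $dA$. Then (1) reads $d{*du}=-2u\,dA$. For scalar or vector-valued $f$, put
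$$Q(f)=\int|df|^2-2\int|f|^2\,dA .$$
The kernel of the associated bilinear form on scalar functions is $\mathcal N$. Call $f$ *balanced* if $\int f\,dA=0$. Elements of $\mathcal N$ are balanced.

The map $\Phi$ is $\lambda_1$-minimal exactly when $Q\ge0$ on balanced functions. On these functions $\int|df|^2$ is equivalent to the squared $H^1$ norm, and $\int f^2dA$ is a compact quadratic form. So in the $\lambda_1$-minimal case the spectral theorem gives $c_0>0$ with
$$Q(f)\ge c_0\operatorname{dist}_{H^1}(f,\mathcal N)^2\quad\text{for all balanced } f.\tag{2}$$
We apply (2) componentwise to vector-valued maps.

At a regular point of $\Phi$, write a vector as $X=(X\cdot\Phi)\Phi+X^\top+X^\perp$, where $X^\top$ is tangent to the surface and $X^\perp$ is normal to it within $\mathbb S^n$. For $a\in\mathbb R^{n+1}$ put
$$Y_a=a-(a\cdot\Phi)\Phi .$$
If $Y_a\equiv0$, then $a$ is parallel to every $\Phi(x)$, so $a=0$. Since $a\cdot\int Y_a\,dA=\int|Y_a|^2dA$, the linear map $a\mapsto\int Y_a\,dA$ is invertible. Hence **every map $\Sigma\to\mathbb R^{n+1}$ can be balanced by adding some $Y_a$.**

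**Lemma 2.** *Let $\Phi$ be a full branched minimal immersion with $n\ge3$.*

(a) *$\mathrm{II}\ne0$ on a dense set of regular points.*

(b) *If a smooth map $X:\Sigma\to\mathbb R^{n+1}$ satisfies $X=X^\top$ and $(dX)^\perp=0$ at all regular points, then $X=0$.*

(c) *If $a\in\mathbb R^{n+1}$ and $a^\perp=0$ at all regular points, then $a=0$.*

*Proof.* (a) Otherwise $\Phi$ maps an open set into a great $2$-sphere. Then $a\cdot\Phi$ vanishes on that set for some $a\neq0$, hence everywhere by Lemma 1. This contradicts fullness.

(b) We have $\mathrm{II}(\cdot,X)=(dX)^\perp=0$. A trace-free symmetric $2\times2$ matrix with nontrivial kernel is zero. So $X=0$ wherever $\mathrm{II}\ne0$, and (a) applies.

(c) Apply (b) to $Y_a$, using $dY_a=-(a\cdot\Phi)\,d\Phi-\Phi\,d(a\cdot\Phi)$. ∎

## 3. First eigenfunctions have nonzero flux

For a harmonic map $\Phi$ and $u\in\mathcal N$, the $\mathbb R^{n+1}$-valued $1$-form
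$$\eta_u=u\,{*d\Phi}-\Phi\,{*du}$$
is closed by (1). We say that $\Phi$ has **injective flux** if $\eta_u$ is exact only for $u=0$.

**Proposition 3.** *A full $\lambda_1$-minimal map $\Phi:\Sigma\to\mathbb S^n$ with $n\ge3$ has injective flux.*

*Proof.* Suppose $\eta_u=dw$ with $w:\Sigma\to\mathbb R^{n+1}$. Put
$$v=w\cdot\Phi,\qquad X=w-v\Phi,\qquad \xi=w\cdot d\Phi=X\cdot d\Phi .$$
All three are smooth on $\Sigma$, including at branch points. Since $\Phi\cdot dw=-{*du}$,
$$\xi=dv+{*du},\qquad dX=u\,{*d\Phi}-v\,d\Phi-\Phi\,\xi.\tag{3}$$

We first show that $v\in\mathcal N$. We have
$$\sum_i dw_i\wedge *d\Phi_i=\sum_i(u\,{*d\Phi_i}-\Phi_i\,{*du})\wedge *d\Phi_i=0,$$
and therefore
$$d{*dv}=d{*\xi}=d(w\cdot *d\Phi)=-2v\,dA .$$

Exact and coexact forms are $L^2$-orthogonal, so
$$\int|\xi|^2=\int|du|^2+\int|dv|^2=2\int(u^2+v^2)\,dA .$$
The forms $d\Phi_i$ and $*d\Phi_i$ are pointwise orthogonal, $\Phi\cdot d\Phi=0$, and $|d\Phi|_g^2=2$. Hence (3) gives
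$$\int|dX|^2=2\int(u^2+v^2)\,dA+\int|\xi|^2=2\int|\xi|^2 .$$
Since $\Phi$ is isometric, $|\xi|_g=|X^\top|$. Also $X\cdot\Phi=0$. We conclude that
$$Q(X)=-2\int|X^\perp|^2\,dA.\tag{4}$$

Replacing $w$ by $w+a$ replaces $X$ by $X+Y_a$, so we may assume that $X$ is balanced. Then $Q(X)\ge0$, and (4) forces $X^\perp=0$. By (3), $(dX)^\perp=0$ as well. Lemma 2(b) gives $X=0$. Then $\xi=0$, and so $u=0$. ∎

Identity (4) was derived before balancing. Taking $u=0$ and $w=a$ in it gives
$$Q(Y_a)=-2\int|a^\perp|^2\,dA.\tag{5}$$

## 4. Averaging the associated family

In this section $\Phi$ is any vector solution of (1) with $\Phi\cdot\Phi=1$. View $\Phi$ as a column and define the skew matrix-valued $1$-form
$$\omega=d\Phi\,\Phi^{\mathsf T}-\Phi\,d\Phi^{\mathsf T},\qquad\text{so that}\qquad \omega s=(s\cdot\Phi)\,d\Phi-(s\cdot d\Phi)\,\Phi .$$
From $\Phi\cdot\Phi=1$ we get $d\omega=-2\,d\Phi\wedge d\Phi^{\mathsf T}=2\,\omega\wedge\omega$. From (1) we get $d{*\omega}=0$. Every matrix-valued $1$-form on a Riemann surface satisfies
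$$*\omega\wedge*\omega=\omega\wedge\omega,\qquad\omega\wedge*\omega+*\omega\wedge\omega=0.$$
Consequently the form
$$\alpha_\theta=(\cos\theta-1)\,\omega+\sin\theta\,{*\omega}$$
satisfies
$$d\alpha_\theta+\alpha_\theta\wedge\alpha_\theta=\big[2(\cos\theta-1)+(\cos\theta-1)^2+\sin^2\theta\big]\,\omega\wedge\omega=0 .$$

Let $\widetilde\Sigma$ be the universal cover, with deck group $\Gamma$ and base point $x_0$. By the last identity there is a unique $U_\theta:\widetilde\Sigma\to SO(n+1)$ with
$$dU_\theta=U_\theta\alpha_\theta,\qquad U_\theta(x_0)=I .$$
It depends smoothly on $\theta$, and $U_0=I$. By uniqueness, $U_\theta(\gamma x)=\rho_\theta(\gamma)U_\theta(x)$, where $\rho_\theta(\gamma)=U_\theta(\gamma x_0)$ is an orthogonal representation of $\Gamma$.

The *associated family* is $\Phi_\theta=U_\theta\Phi:\widetilde\Sigma\to\mathbb S^n$. It satisfies
$$\Phi_\theta(\gamma x)=\rho_\theta(\gamma)\Phi_\theta(x),\qquad d\Phi_\theta=U_\theta(\cos\theta\,d\Phi+\sin\theta\,{*d\Phi}).\tag{6}$$

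**Proposition 4.** *Each $\Phi_\theta$ solves (1), and the kernel*
$$R(x,y)=\int_{-\pi/2}^{\pi/2}\Phi_\theta(x)\cdot\Phi_\theta(y)\,d\theta,\qquad x,y\in\widetilde\Sigma,$$
*depends only on $V$, and not otherwise on $\Phi$ or $n$.*

*Proof.* Put $\zeta=e^{-i\theta}$, $\omega'=\omega(\partial_z)$ and $\omega''=\omega(\partial_{\bar z})$. Let $D'=\partial_z-\omega'$ and $D''=\partial_{\bar z}-\omega''$. For any vector function $s$,
$$\partial_z(U_\theta s)=U_\theta(D'+\zeta\omega')s,\qquad \partial_{\bar z}(U_\theta s)=U_\theta(D''+\zeta^{-1}\omega'')s .$$
We have $\omega'\Phi=\Phi_z$ and $\omega''\Phi_z=-V\Phi$, so $D'\Phi=0$ and $D''\Phi_z=0$. Thus $\partial_z\Phi_\theta=\zeta U_\theta\Phi_z$ and $\partial_{\bar z}\partial_z\Phi_\theta=-V\Phi_\theta$.

For $k\ge1$, consider
$$\partial_z^k\Phi_\theta\cdot\Phi_\theta=\big((D'+\zeta\omega')^k\Phi\big)\cdot\Phi .$$
The operator $D'$ preserves the splitting $\mathbb C^{n+1}=\mathbb C\Phi\oplus\{s:s\cdot\Phi=0\}$, while $\omega'$ interchanges the two summands. So only terms with an even number of factors $\omega'$ contribute. The term with no such factor vanishes because $D'\Phi=0$. The expression is therefore a polynomial in $e^{-2i\theta}$ without constant term, and its integral over $[-\pi/2,\pi/2]$ is zero.

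For fixed $y$, it follows that $u=R(\cdot,y)$ is a real solution of (1) with $u(y)=\pi$ and $\partial_z^ku(y)=0$ for all $k\ge1$. By Lemma 1 there is only one such solution. ∎

## 5. Recovering the coordinate functions

In this section $\Phi:\Sigma\to\mathbb S^n$ is a full harmonic map with injective flux. Fix generators $\gamma_1,\dots,\gamma_r$ of $\Gamma$. Differentiating $dU_\theta=U_\theta\alpha_\theta$ at $\theta=0$ gives
$$F_j:=\frac{d}{d\theta}\Big|_{\theta=0}\rho_\theta(\gamma_j)=\int_{x_0}^{\gamma_jx_0}*\omega .$$

**Lemma 5.** (a) *$\bigcap_j\ker F_j=0$.*

(b) *If $\sin\theta\ne0$, then $\rho_\theta$ has no nonzero fixed vector.*

*Proof.* (a) We have $(*\omega)a=\eta_{a\cdot\Phi}$. If all $F_ja$ vanish, this form has no periods and is exact. Then $a\cdot\Phi=0$, and $a=0$ by fullness.

(b) Let $a$ be a fixed vector. Then $s=U_\theta^{-1}a$ descends to $\Sigma$ and satisfies $ds=-\alpha_\theta s$. By Proposition 4, $u=s\cdot\Phi=a\cdot\Phi_\theta$ belongs to $\mathcal N$.

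Write $c=\cos\theta$, $\sigma=\sin\theta$ and $\beta=s\cdot d\Phi$. By (6), $du=(c+\sigma*)\beta$, so $\beta=(c-\sigma*)du$. Hence
$$(1-c-\sigma*)\beta=\beta-du=-(1-c+\sigma*)du .$$
It follows that
$$ds=(1-c-\sigma*)(u\,d\Phi-\Phi\beta)=(1-c)\,d(u\Phi)-\sigma\,\eta_u .$$
As $\sigma\ne0$, the form $\eta_u$ is exact, so $u=0$. Then $s$ is constant and $s\cdot\Phi=0$. Fullness gives $s=0$, so $a=0$. ∎

In the group algebra $\mathbb R[\Gamma]$, put
$$\tau=\frac1{4r}\sum_{j=1}^r(2+\gamma_j+\gamma_j^{-1}),\qquad \tau^N=\sum_\gamma p_N(\gamma)\,\gamma .$$
So $p_N$ is the finitely supported law of a lazy random walk after $N$ steps. The matrix
$$P=\frac1{4r}\sum_jF_j^{\mathsf T}F_j$$
is positive definite by Lemma 5(a).

**Proposition 6.** *For all $x,y\in\widetilde\Sigma$,*
$$G(x,y):=\lim_{N\to\infty}\sqrt N\sum_\gamma p_N(\gamma)R(\gamma x,y)=\sqrt\pi\,\big(P^{-1/2}\Phi(x)\big)\cdot\Phi(y).\tag{7}$$

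*Proof.* Since $\rho_\theta$ is orthogonal,
$$T_\theta:=\rho_\theta(\tau)=I-\frac1{4r}\sum_j(\rho_\theta(\gamma_j)-I)^{\mathsf T}(\rho_\theta(\gamma_j)-I).\tag{8}$$
Thus $T_\theta$ is symmetric, $0\le T_\theta\le I$, and $T_\theta=I-\theta^2P+O(|\theta|^3)$.

By Lemma 5(b), $I-T_\theta$ is positive definite for $0<|\theta|\le\pi/2$. Using $P>0$ near $\theta=0$ and compactness elsewhere, we find $\kappa>0$ with
$$\|T_\theta\|\le e^{-\kappa\theta^2}\qquad(|\theta|\le\pi/2).\tag{9}$$

By (6),
$$\sqrt N\sum_\gamma p_N(\gamma)R(\gamma x,y)=\sqrt N\int_{-\pi/2}^{\pi/2}\big(T_\theta^N\Phi_\theta(x)\big)\cdot\Phi_\theta(y)\,d\theta.\tag{10}$$
Substitute $\theta=t/\sqrt N$. By (9), the new integrand is bounded by $e^{-\kappa t^2}$. It converges pointwise to $(e^{-t^2P}\Phi(x))\cdot\Phi(y)$. Dominated convergence and $\int_{\mathbb R}e^{-t^2P}dt=\sqrt\pi\,P^{-1/2}$ give (7). ∎

**Corollary 7.** *If $\Psi:\Sigma\to\mathbb S^m$ is harmonic with the same energy density as $\Phi$, then $E_\Psi\subset E_\Phi$.*

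*Proof.* The vectors $P^{-1/2}\Phi(y)$ span $\mathbb R^{n+1}$, so (7) gives
$$E_\Phi=\operatorname{span}\{G(\cdot,y):y\in\widetilde\Sigma\}.$$
By Proposition 4, the right side depends only on $V$. So any two full harmonic maps with injective flux and the same energy density have the same coordinate space.

Regard $\Xi=(\Phi,\Psi)/\sqrt2$ as a full map into the unit sphere of its linear span. It solves (1), so it is harmonic with density $V$. It has injective flux because $\Phi$ does. Hence $E_\Psi\subset E_\Xi=E_\Phi$. ∎

## 6. Proof of Theorem A

From now on $\Phi$ is full and $\lambda_1$-minimal with $n\ge3$. Part (2) of Theorem A follows from Proposition 3 and Corollary 7.

**Lemma 8.** *If a real symmetric matrix $B$ satisfies $B\Phi\cdot\Phi=0$ and $B\Phi_z\cdot\Phi_z=0$, then $B=0$.*

*Proof.* Suppose $B\neq0$, and let $\mu$ be an eigenvalue of $B$ of largest absolute value. Then $I-B/\mu$ is positive semidefinite and singular. The map
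$$\Xi=(I-B/\mu)^{1/2}\Phi$$
has unit length, is weakly conformal, and solves (1). It therefore induces the same metric $g$ and is $\lambda_1$-minimal. Moreover $\dim E_\Xi\le n$.

If $\dim E_\Xi\le3$, then $\Xi$ maps into a great $2$-sphere, so $g$ has curvature $1$ at regular points. The Gauss equation $K=1-\frac12|\mathrm{II}|^2$ for $\Phi$ then contradicts Lemma 2(a).

So $\Xi$ is full in a sphere of dimension at least $3$. Proposition 3 and Corollary 7, applied to $\Xi$, give $E_\Phi\subset E_\Xi$. This is impossible since $\dim E_\Phi=n+1$. ∎

**Proposition 9.** *If $\Psi:\Sigma\to\mathbb S^m$ is weakly conformal and its coordinates lie in $\mathcal N$, then $\Psi=J\Phi$ for a linear isometric embedding $J$.*

*Proof.* By Theorem A(2), $\Psi=J\Phi$ with $J$ linear. Apply Lemma 8 to $B=J^{\mathsf T}J-I$. ∎

We now recall the Li–Yau argument. Let $\Psi:\Sigma\to\mathbb S^m$ be a branched conformal immersion.

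The energy $\mathcal W(\Psi)$ is Möbius invariant even in the presence of branch points. Indeed, the form $(1+|\mathbf h|^2-K)\,dA_\Psi$ is pointwise invariant at regular points. If $M^*g_{\rm can}=e^{2f}g_{\rm can}$, then $K\,dA_\Psi$ changes by the smooth exact form $-d{*d}(f\circ\Psi)$. In particular $A_c(\Psi)\le\mathcal W(\Psi)$.

The fibres of $\Psi$ are countable, so the measure $\Psi_*(dA)$ has no atoms. By Hersch's lemma [H, LY], there is a Möbius transformation $M$ such that $M\circ\Psi$ is balanced. Then
$$0\le Q(M\circ\Psi)=2\,\mathrm{Area}(M\circ\Psi)-2A\le2(A_c(\Psi)-A)\le2(\mathcal W(\Psi)-A).\tag{11}$$
If $A_c(\Psi)=A$, then (2) shows that the coordinates of $M\circ\Psi$ lie in $\mathcal N$. By Proposition 9,
$$A_c(\Psi)=A\quad\Longrightarrow\quad\Psi=M^{-1}\circ J\Phi.\tag{12}$$

*Proof of Theorem A(1).* Let $\Psi$ be $\lambda_1$-minimal. Then $\mathcal W(\Psi)=\mathrm{Area}(\Psi)$, so (11) gives $\mathrm{Area}(\Psi)\ge A$. The derivation of (11) used only that $\Phi$ is $\lambda_1$-minimal, so we may exchange the two maps. Hence $\mathcal W(\Psi)=A$, and (11) and (12) give $\Psi=M^{-1}\circ J\Phi$.

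The conformal factor of $M^{-1}$ has the form
$$e^{f(p)}=\frac{\sqrt{1-|a|^2}}{1+a\cdot p},\qquad |a|<1.$$
In the metric $e^{2f}g_{\rm can}$, the minimal surface $J\Phi$ has mean curvature vector $-e^{-2f}(\nabla f)^\perp$. This vanishes because $\Psi$ is minimal. So $a^\perp=0$ along $J\Phi$.

The component of $a$ orthogonal to the range of $J$ is normal to the surface, so it vanishes. The remaining component vanishes by Lemma 2(c). Thus $a=0$ and $M$ is an isometry. ∎

## 7. Proof of Theorem B

On fields $X$ with $X\cdot\Phi=0$, the second variation of the energy at $\Phi$ is $Q(X)$. So a Jacobi field is such a field with $Q(X,Y)=0$ whenever $Y\cdot\Phi=0$.

**Step 1: the coordinates of $X$ lie in $\mathcal N$.** Choose $a$ such that $X+Y_a$ is balanced. By (5),
$$0\le Q(X+Y_a)=Q(Y_a)=-2\int|a^\perp|^2dA .$$
Lemma 2(c) gives $a=0$. So $X$ is balanced and $Q(X)=0$, and (2) applies.

**Step 2: $X$ is linear in $\Phi$.** We linearize §§4–5 by working over the algebra $\mathbb D=\mathbb R[\varepsilon]/(\varepsilon^2)$.

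The map $\hat\Phi=\Phi+\varepsilon X$ satisfies $\hat\Phi\cdot\hat\Phi=1$ and solves (1) with the same $V$. The computations of §4 use only these two identities and the solution of a flat linear system, so they hold over $\mathbb D$. They produce $\hat\Phi_\theta$, $\hat\rho_\theta$ and $\hat R$, with $\hat\rho_\theta^{\mathsf T}\hat\rho_\theta=I$ and $\hat\rho_0=I$.

The $\varepsilon$-coefficient of $\hat R(\cdot,y)$ solves (1), and it vanishes at $y$ together with all its $\partial_z$-derivatives. By Lemma 1, $\hat R=R$.

Formula (8) over $\mathbb D$ gives
$$\hat T_\theta=T_\theta+\varepsilon S_\theta=I-\theta^2(P+\varepsilon P_1)+O(|\theta|^3)$$
for some matrix $P_1$. In particular $\|S_\theta\|\le C\theta^2$. The $\varepsilon$-coefficient of $\hat T_\theta^N$ is
$$\sum_{j=0}^{N-1}T_\theta^jS_\theta T_\theta^{N-1-j}.$$
By (9), for $\theta=t/\sqrt N$ and $N\ge2$ its norm is at most $Ct^2e^{-\kappa t^2/2}$.

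So dominated convergence applies to both coefficients of (10) over $\mathbb D$, and gives
$$G(x,y)=\big((C_0+\varepsilon C_1)\hat\Phi(x)\big)\cdot\hat\Phi(y),\qquad C_0+\varepsilon C_1=\int_{\mathbb R}e^{-t^2(P+\varepsilon P_1)}dt .$$
The left side has no $\varepsilon$-term. Therefore
$$C_0X(x)\cdot\Phi(y)=-C_1\Phi(x)\cdot\Phi(y)-C_0\Phi(x)\cdot X(y).$$
For fixed $y$, the right side belongs to $E_\Phi$ as a function of $x$. Since $C_0=\sqrt\pi P^{-1/2}$ is invertible and $\Phi$ is full, $X=L\Phi$ for a constant matrix $L$.

**Step 3: integration.** Write $L=Z+B$ with $Z$ skew and $B$ symmetric. Then $B\Phi\cdot\Phi=X\cdot\Phi=0$. For small $t$, the maps
$$e^{tZ}(I+2tB)^{1/2}\Phi$$
have unit length and solve (1), so they are harmonic. Their derivative at $t=0$ is $X$.

If $X_z\cdot\Phi_z=0$, then $B\Phi_z\cdot\Phi_z=0$, and $B=0$ by Lemma 8. ∎

## 8. Proof of Theorem C

Part (1) follows from (11), (12) and the Möbius invariance of $\mathcal W$.

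For the other parts we use a compactness argument. Let $\Psi_k:\Sigma\to\mathbb S^m$ be balanced and weakly conformal with $Q(\Psi_k)\to0$. The sequence is bounded in $H^1$. By (2) and $\dim\mathcal N<\infty$, a subsequence converges strongly in $H^1$ to a map with coordinates in $\mathcal N$. The limit has unit length and is weakly conformal, so by Proposition 9 it equals $J\Phi$. In particular $m\ge n$. Together with (11), this proves (2).

For (3), put $\delta(\Psi)=\min_{O\in O(n+1)}\|O\Psi-\Phi\|_{H^1}$. By (11), it suffices to show that $\delta(\Psi)^2\le C\,Q(\Psi)$ for balanced weakly conformal maps $\Psi:\Sigma\to\mathbb S^n$.

Suppose instead that there are such maps with $\delta_k=\delta(\Psi_k)>0$ and $Q(\Psi_k)/\delta_k^2\to0$. Since $\delta_k^2\le C(1+Q(\Psi_k))$, we have $Q(\Psi_k)\to0$. The compactness argument then gives $\delta_k\to0$.

After applying an orthogonal map to $\Psi_k$, we may assume $\delta_k=\|\Psi_k-\Phi\|_{H^1}$. Put $X_k=(\Psi_k-\Phi)/\delta_k$. This map is balanced and has norm $1$. Because $O=I$ attains the minimum, $X_k$ is $H^1$-orthogonal to $Z\Phi$ for every skew matrix $Z$.

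The coordinates of $\Phi$ lie in the kernel of $Q$, so $Q(X_k)=Q(\Psi_k)/\delta_k^2\to0$. By (2), a subsequence of $X_k$ converges strongly in $H^1$ to a map $X$ of norm $1$ with coordinates in $\mathcal N$.

Unit length and conformality of $\Psi_k$ give
$$2X_k\cdot\Phi+\delta_k|X_k|^2=0,\qquad 2(X_k)_z\cdot\Phi_z+\delta_k(X_k)_z\cdot(X_k)_z=0 .$$
Passing to the limit in $L^1$ gives $X\cdot\Phi=0$ and $X_z\cdot\Phi_z=0$. So $X$ is a Jacobi field, and by Theorem B it equals $Z\Phi$ with $Z$ skew. But $X$ is nonzero and orthogonal to all such fields, a contradiction. ∎

## 9. Proof of Proposition D

Section 2, and the deduction of Theorem A(1) from Proposition 9, do not need orientability. So it suffices to prove Proposition 9 for $\Sigma$. If the lift of $\Phi$ is $\lambda_1$-minimal, apply that proposition on the orientation cover.

Suppose instead that $d=\dim\mathcal N\le7$, and let $\Psi$ be as in Proposition 9. Let $e:\Sigma\to\mathbb R^d$ list a basis of $\mathcal N$, and write $\Phi=L_1e$ and $\Psi=L_2e$. Let $b$ be the complex bilinear form with matrix $L_2^{\mathsf T}L_2-L_1^{\mathsf T}L_1$. Since $L_1$ is onto, it suffices to show that $b=0$.

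On a coordinate disc put $e_k=\partial_z^ke$ and $b_k=b(e_k,e_0)$. Unit length and conformality give $b_0=0$ and $b(e_1,e_1)=0$.

If every $b_k$ vanishes on the disc, Lemma 1 gives $b(e(x),e(y))=0$ for all $x\in\Sigma$ and all $y$ in the disc. By unique continuation these vectors $e(y)$ span $\mathbb R^d$, so $b=0$.

Otherwise let $q$ be the least index with $b_q\not\equiv0$. Repeated differentiation gives
$$b(e_i,e_j)=0\quad(i+j<q),\qquad b(e_i,e_j)=(-1)^jb_q\quad(i+j=q).\tag{13}$$
Symmetry of $b$ forces $q$ to be even, and $q\neq0,2$ by the two identities above. So $q\ge4$.

We claim that
$$b(e_j,\bar e_k)=0\qquad(0\le j,k<q).\tag{14}$$
This holds if $j=0$ or $k=0$. For $k\ge1$, the vector $\partial_z\bar e_k=-\partial_{\bar z}^{k-1}(Ve)$ is a combination of $\bar e_0,\dots,\bar e_{k-1}$. So (14) follows by induction on $j$ from
$$b(e_{j+1},\bar e_k)=\partial_z\,b(e_j,\bar e_k)-b(e_j,\partial_z\bar e_k).$$

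At a point where $b_q\ne0$, use $b$ to pair the two lists
$$(e_1,\dots,e_q,\ \bar e_0,\dots,\bar e_{q-1})\quad\text{and}\quad(e_0,\dots,e_{q-1},\ \bar e_1,\dots,\bar e_q).$$
The resulting $2q\times2q$ matrix is block triangular by (14). By (13) and its conjugate, each diagonal block is anti-triangular with nonzero anti-diagonal entries. Hence $d\ge\operatorname{rank}b\ge2q\ge8$, a contradiction. So $b=0$.

It remains to check the multiplicity bound. For a smooth conformal metric $h$, the space $\mathcal N$ is the eigenspace of the second eigenvalue of the Schrödinger operator $-\operatorname{div}_h\nabla-|d\Phi|_h^2$. The multiplicity of that eigenvalue is at most $5-\chi(\Sigma)$ when $\chi(\Sigma)<0$ [Se], and at most $5$ on the projective plane and the Klein bottle [Na]. So $d\le7$ whenever $\chi(\Sigma)\ge-2$. ∎

## References

- [Ca] E. Calabi, *Minimal immersions of surfaces in Euclidean spheres*, J. Differential Geom. 1 (1967).
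- [CKM] D. Cianci, M. Karpukhin, V. Medvedev, *On branched minimal immersions of surfaces by first eigenfunctions*, arXiv:1711.05916.
- [DV] M. Dajczer, Th. Vlachos, *Isometric deformations of isotropic surfaces*, arXiv:1507.01907.
- [EI1] A. El Soufi, S. Ilias, *Immersions minimales, première valeur propre du laplacien et volume conforme*, Math. Ann. 275 (1986).
- [EI2] A. El Soufi, S. Ilias, *Riemannian manifolds admitting isometric immersions by their first eigenfunctions*, Pacific J. Math. 195 (2000).
- [H] J. Hersch, *Quatre propriétés isopérimétriques de membranes sphériques homogènes*, C. R. Acad. Sci. Paris 270 (1970).
- [KNPS] M. Karpukhin, M. Nahon, I. Polterovich, D. Stern, *Stability of isoperimetric inequalities for Laplace eigenvalues on surfaces*, arXiv:2106.15043.
- [KPS] M. Karpukhin, R. Petrides, D. Stern, *Existence of metrics maximizing the first Laplace eigenvalue on closed surfaces*, arXiv:2505.05293.
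- [KW] R. Kusner, P. Wang, *Willmore stability of minimal surfaces in the n-sphere*, arXiv:2611.26238.
- [LWX] Y. Lü, P. Wang, Z. Xie, *Classification of minimal immersions of conformally flat 3-tori and 4-tori into spheres by the first eigenfunctions*, arXiv:2212.02368.
- [LY] P. Li, S.-T. Yau, *A new conformal invariant and its applications to the Willmore conjecture and the first eigenvalue of compact surfaces*, Invent. Math. 69 (1982).
- [MR] S. Montiel, A. Ros, *Minimal immersions of surfaces by the first eigenfunctions and conformal area*, Invent. Math. 83 (1986).
- [Na] N. Nadirashvili, *Multiple eigenvalues of the Laplace operator*, Math. USSR-Sb. 61 (1988).
- [Po] K. Pohlmeyer, *Integrable Hamiltonian systems and interactions through quadratic constraints*, Comm. Math. Phys. 46 (1976).
- [Ra] J. Ramanathan, *Rigidity of minimal surfaces in $S^3$*, Manuscripta Math. 60 (1988).
- [Ro] A. Ros, *Minimal immersions by first eigenfunctions of Riemann surfaces with large conformal automorphism groups. The Klein quartic*, arXiv:2610.25592.
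- [Se] B. Sévennec, *Multiplicity of the second Schrödinger eigenvalue on closed surfaces*, Math. Ann. 324 (2002).
- [Si] J. Simons, *Minimal varieties in Riemannian manifolds*, Ann. of Math. 88 (1968).
- [ST] B. Smyth, G. Tinaglia, *The number of constant mean curvature isometric immersions of a surface*, arXiv:0811.1231.
- [U] K. Uhlenbeck, *Harmonic maps into Lie groups (classical solutions of the chiral model)*, J. Differential Geom. 30 (1989).
- [Ve] I. N. Vekua, *New Methods for Solving Elliptic Equations*, North-Holland, 1967.
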